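# A quasi-polynomial algorithm for discriminative clustering of log-concave mixtures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Discriminative clustering seeks to do without labels what Fisher's discriminant analysis does with them. We show that this is possible in quasi-polynomial time, with no parametric model for the groups. We consider $K$ groups in dimension $p$, with weights at least $1/\mathrm{poly}(K)$. Each group has an arbitrary unknown log-concave law or, more generally, satisfies a Poincaré inequality. The covariance matrices are unknown and need only be comparable with one another. If the means are at Mahalanobis distance $\mathrm{polylog}(K)$, our algorithm finds $K$ and classifies with error $1/\mathrm{poly}(K)$ in time $p^{\mathrm{polylog}(K)}$, times the logarithm of a condition number. The required separation does not depend on the dimension. The algorithm combines a filtering step, which isolates pieces of the sample satisfying a polynomial Poincaré inequality, with a Fisher step, which recovers discriminant directions from the cumulants of these pieces.

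**Keywords:** Mixture model · High dimensionality · Linear discriminant analysis · Log-concave distributions · Cumulants

## 1 Introduction

Groups that are far apart in the metric of their within-class covariance are easy to separate once labels are available. Without labels, this metric is hidden, and the directions of largest variance may say nothing about the groups. This difficulty motivates the Fisher-EM algorithm (Bouveyron and Brunet, 2012) and its Bayesian version (Jouvin, Bouveyron and Latouche, 2021). Both alternate between a partition and a discriminative subspace. They perform well in experiments, but they assume Gaussian groups and may stop at a poor local optimum. In this paper, we ask whether a discriminative structure can provably be found whenever it exists.

### 1.1 High-dimensional clustering in a known metric

Let $w$ be a lower bound on the mixture weights. The problem is well understood when separation is measured against the largest standard deviation of the groups. Spectral methods handle log-concave groups at a separation polynomial in $1/w$ (Kannan, Salmasian and Vempala, 2008). Higher moments reach a logarithmic separation in quasi-polynomial time, both for Gaussian groups (Diakonikolas, Kane and Stewart, 2018; Hopkins and Li, 2018) and under a Poincaré inequality (Kothari and Steinhardt, 2017). Liu and Li (2022) obtain polynomial time for translates of a known law, and Storozhenko (2026) extends the moment certificates to all log-concave laws.

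None of these guarantees is affine invariant. They do not cover thin parallel groups, which are the reason for using Fisher's criterion.

### 1.2 Discriminative subspace: clustering in an unknown metric

Isotropic PCA (Brubaker and Vempala, 2008) is affine invariant, but needs a separation polynomial in $1/w$. Methods based on certified anti-concentration allow arbitrary covariances and some non-Gaussian laws (Bakshi and Kothari, 2020; Bakshi et al., 2024). The exponent of $p$ in their cost grows at least polynomially with $K$. There is strong evidence that this is unavoidable when the weights are exponentially small, even for Gaussian groups with a common covariance (Diakonikolas, Kane and Stewart, 2017; Bruna et al., 2021).

Buhai and Steurer (2023) conjectured that polynomially bounded weights remove this obstruction for Gaussian groups with a common covariance. They obtained a full clustering for colinear or bounded means, and in general a bipartition that separates one pair of groups. Anderson et al. (2024) obtained a full clustering in time $p^{O(\log^2(1/w))}f(1/w)$, where their bound on $f$ is a tower of four exponentials. These two works are the closest to ours.

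Both recognize a discriminant direction by its departure from Gaussian moments. This criterion is lost when the noise has unknown shape. For instance, noise that is uniform on a cube has $p$ strongly non-Gaussian directions, none of which need be discriminant.

### 1.3 Contribution and organization of the paper

We give a quasi-polynomial algorithm for groups of unknown and possibly different shapes, at a polylogarithmic Mahalanobis separation. Section 2 states the model and the results. Section 3 describes the algorithm and the selection of $K$. Proofs are gathered in the Appendix. The contribution is theoretical, and the exponents are far too large for practical use.

Several tools are borrowed:

- Splitting a sample into overlapping subsets is the multifilter of Diakonikolas, Kane and Stewart (2018) and Diakonikolas, Kane and Kongsgaard (2020).
- Iterating a Poincaré inequality on polynomials with centered derivatives appears in Kothari and Steinhardt (2017) and Liu and Li (2022). Cumulant bounds of the form used here are central in Bizeul, Klartag and Lehec (2026).
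- Large weights were first used to rule out Gaussian moments by Buhai and Steurer (2023).
- Random contractions are standard in tensor decomposition (e.g. Schramm and Steurer, 2017), and restriction to a slab is standard in halfspace learning.

The new elements are a filter that enforces a polynomial Poincaré inequality at a scale independent of degree and dimension, and a search for discriminant directions that needs no model of the noise.

## 2 The nonparametric discriminative mixture

### 2.1 The model

Write $\|x\|_A=(x^\top Ax)^{1/2}$, and $|x|$ for the Euclidean norm. Observations are drawn independently from $P=\sum_{k=1}^K\pi_kP_k$ on $\mathbb R^p$, with $p\ge2$. Each $P_k$ has a density, a mean $m_k$ and a covariance $S_k$. We are given $w\in(0,1]$ and $\psi,\gamma,B\ge1$ such that the following hold.

- **(A1)** $\pi_k\ge w$ for all $k$.
- **(A2)** $\operatorname{Var}_{P_k}f\le\psi\,\mathbb E_{P_k}\|\nabla f\|_{S_k}^2$ for all $k$ and all Lipschitz $f$.
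- **(A3)** Some unknown $S\succ0$ satisfies $S/\gamma\preceq S_k\preceq S$ for all $k$, and $\operatorname{Cov}(P)\preceq e^BS$.

The separation is $\Delta=\min_{k\ne l}\|m_k-m_l\|_{S^{-1}}$. All these quantities are affine invariant.

Gaussian laws satisfy (A2) with $\psi=1$. Every log-concave law satisfies it with a universal constant, by the Kannan–Lovász–Simonovits theorem (Bizeul, Klartag and Lehec, 2026, Theorem 1.1). This is our only use of that theorem.

### 2.2 Main results

Given a target error $\varepsilon\in(0,1)$, put
$$\lambda=\lceil c_0\,\psi\gamma\log(e/(w\varepsilon))\rceil,$$
where $c_0$ is a large universal constant. Time counts real arithmetic operations, including elementary functions, eigendecompositions and random draws.

**Theorem 1** (Proof in Appendix A.10). *Assume (A1)–(A3) and $\Delta\ge\lambda^{343}$. There is an algorithm that uses $p^{\lambda^{O(1)}}$ unlabeled observations and time $B\,p^{\lambda^{O(1)}}$, and that returns, with probability at least $0.97$, the number $K$ and a classifier $\hat z$ such that, up to relabeling,*
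$$P_k(\hat z(y)\ne k)\le\varepsilon\qquad\text{for every }k.$$

The main step is an estimate of the hidden metric, which requires no separation.

**Theorem 2** (Proof in Appendix A.10). *Assume (A1)–(A3). With the same resources, one can compute a list of $p^{\lambda^{O(1)}}$ matrices that, with probability at least $0.98$, contains some $H$ with $S\preceq H\preceq\lambda^{229}S$.*

Taking $\varepsilon=1/(100n_0)$ in Theorem 1 labels $n_0$ further observations without any error, with probability at least $0.95$. Their scatter matrices and their Fisher subspace are then exactly those of supervised discriminant analysis.

Neither polylogarithm in Theorem 1 can be replaced by a constant, at least for statistical query algorithms. Two Laplace groups need a separation of order $\log(1/\varepsilon)$. Statistical query algorithms need $p^{\Omega(\log K)}$ resources even for equally weighted Gaussian groups with a common covariance (Diakonikolas et al., 2025).

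### 2.3 Link with Gaussian subspace clustering models

In the discriminative latent mixture, given the latent means $\mu_k$, one has $m_k=U\mu_k$ and $S_k=D\operatorname{diag}(\Sigma_k,\beta_kI)D^\top$, where $D$ is orthogonal and begins with the columns of $U$. Suppose that $\Sigma/\gamma\preceq\Sigma_k\preceq\Sigma$ and $\beta/\gamma\le\beta_k\le\beta$. Then Theorem 1 applies with $\psi=1$ and $\Delta=\min_{k\neq l}\|\mu_k-\mu_l\|_{\Sigma^{-1}}$.

This covers the twelve submodels of Jouvin, Bouveyron and Latouche (2021), however large the noise level $\beta$. The guarantee survives an unknown linear transformation of the data, and the replacement of each Gaussian by any log-concave law with the same two moments.

## 3 Clustering with the Fisher-filter algorithm

The algorithm maintains a matrix $H$, called *valid* if $S\preceq H$, and shrinks it toward $S$. It uses three steps:

- The filtering step covers the groups by a few well-concentrated cells.
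- The pooling step replaces $H$ by a within-cell covariance.
- The Fisher step finds the directions in which this covariance is still too large.

The Fisher step succeeds only with quasi-polynomially small probability. We therefore repeat the whole procedure and select among its outputs.

### 3.1 Notation

Let $M$ be the power of two in $[\lambda^{57},2\lambda^{57})$, and set
$$L=\lambda^5,\quad R=M^3,\quad \rho=M^{-12},\quad \alpha=e^{-2M^2},\quad r=2\sqrt{p/\alpha},\quad \delta=r^{-10M}.$$
The sample size is $n=\lceil(p+1)^{2M}\delta^{-3}\rceil=p^{\lambda^{O(1)}}$. Since $c_0$ is large, $\lambda$ exceeds every numerical constant below, and $e^{-\lambda}$ is smaller than each fixed power of $w\varepsilon/\lambda$ that occurs.

Let $G_k$ be the set of observations drawn from $P_k$ with $\|y-m_k\|_{S^{-1}}\le r$. We assume that the sample is *regular*, an event of probability at least $0.99$ defined in Appendix A.1.

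Each step is carried out in the coordinates $y\mapsto H^{-1/2}y$, and its output is mapped back. **Propositions 1 to 8 are stated in these coordinates for a valid $H$, so that $S\preceq I$.**

For a set $T$ of observations, $\mathbb E_T$, $\bar y_T$ and $C_T$ denote the empirical expectation, mean and covariance, and $\|f\|_s=(\mathbb E_T|f|^s)^{1/s}$. The Frobenius norm of a tensor is $\|\cdot\|_F$. For a symmetric matrix $X$ with positive part $X_+$, put $\|X\|_+=\|X_+\|_F$. This is the distance from $X$ to the negative semidefinite cone. It is subadditive, monotone, and does not increase under compression to a subspace.

### 3.2 The filtering step

**Proposition 1** (Proof in Appendix A.2). *Given a subset $Y$ of the sample, one can compute in time $\mathrm{poly}(n)$ at most $8/w$ subsets of $Y$, called cells, with the following properties.*

1. *Every cell has $|T|\ge wn/4$, and $\sum_T|T|\le2|Y|$.*
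2. *Every cell satisfies, for all polynomials $f$ of degree at most $M$,*
$$\operatorname{Var}_Tf\le16\sum_{i=1}^ML^{2i}\,\mathbb E_T\|\nabla^if\|_F^2.\tag{1}$$
3. *If $Y$ contains a fraction $1-\lambda^{-2}$ of $G_k$, then some cell contains a fraction $1-2\lambda^{-2}$ of $G_k$. We fix one such cell and call it the home of $k$.*

A cell may contain many groups and fragments of groups. Inequality (1) nevertheless controls its geometry.

**Proposition 2** (Proof in Appendix A.3). *Let $T$ be a cell, let $\kappa_j$ be the $j$-th cumulant tensor of the uniform law on $T$, and let $|v|\le1$.*

1. *$\|\langle v,y-\bar y_T\rangle\|_{2s}\le40s^2L$ for every power of two $s\le M/2$.*
2. *If $T'\subset T$ and $|T'|\ge e^{-\lambda}|T|$, then $|\bar y_{T'}-\bar y_T|\le\lambda^8/2$ and $\|C_{T'}-C_T\|_F\le\lambda^{15}$.*
3. *$\|\kappa_j(v,\cdot,\dots,\cdot)\|_F\le(5LM)^j$ for $2\le j\le M$.*
4. *If $T$ is the home of $k$, then $|\bar y_T-m_k|\le\lambda^8$ and $\|S-\lambda C_T\|_+\le\lambda^{16}$.*

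### 3.3 The pooling step

Let $J$ be a nonempty set of group indices. The *defect* of $(Y,J)$ is $|Y\triangle\bigcup_{k\in J}G_k|/n$, and we call $(Y,J)$ a *block* if its defect is at most $\alpha$. Points of $Y$ outside $\bigcup_{k\in J}G_k$ are *strays*. In a block, every $k\in J$ has a home. The algorithm knows $Y$ but not $J$.

Summing over the cells of $Y$, define
$$W=\frac{\lambda}{|Y|}\sum_T|T|\,C_T,\qquad A_J=S+\sum_{k,l\in J}(m_k-m_l)(m_k-m_l)^\top.$$

**Proposition 3** (Proof in Appendix A.4). *In a block, every cell mean is within $\lambda^8$ of some $m_k$ with $k\in J$. Moreover,*
$$S\preceq W\preceq e^\lambda A_J+I/20,\qquad\|W-4\lambda^5S\|_+\le2\lambda^{16}.$$

Thus $W$ is valid, and its excess over $4\lambda^5S$ is small outside a subspace of dimension $\lambda^{O(1)}$. It remains to find the relevant part of that subspace.

### 3.4 The Fisher step

Let $u$ be a direction in which the groups are very thin. The group with the largest $\langle u,m_k\rangle$ lies at a sharp upper edge of the data. Given any estimate $\hat u$, restrict the data to a slab normal to $\hat u$ through this group. On the slab, the error $u-\hat u$ also has an upper edge, so its projection cannot look Gaussian.

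**Proposition 4** (Proof in Appendix A.5). *Let $\xi$ be a bounded centered random variable with standard deviation $s$, and let $q\ge33$ be odd. If $\|\xi_+\|_q<s\sqrt q/2$, then its $j$-th cumulant exceeds $(s/q)^j$ in absolute value for some $3\le j\le q$.*

We turn a large cumulant into a vector correlated with the error. A *random contraction* of a tensor of order $\ell$ leaves one uniformly chosen slot free and fills the others with independent standard Gaussian vectors.

**Proposition 5** (Proof in Appendix A.6). *Let $\Theta\ne0$ have order $\ell\ge2$, and suppose that $|h|\le1$ and $|\langle\Theta,h^{\otimes\ell}\rangle|\ge\rho^\ell\|\Theta\|_F$. A random contraction $v$ of $\Theta$ satisfies $|\langle v,h\rangle|>\rho|v|/2$ with probability at least $e^{-O(\ell/\rho^2)}$.*

This cannot be applied to $\kappa_j$ directly, since $\|\kappa_j\|_F$ may be of order $\sqrt p$. We spread that factor over a long chain. Put $\nu=\lceil\log_2p\rceil$. For a tuple $X$ of $j-2$ vectors, let $A(X)$ be the symmetric matrix $\kappa_j(X,\cdot,\cdot)$. The *$j$-th chain* of the cell is the multilinear form
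$$\Theta_j(x,X_1,\dots,X_{2\nu},x')=x^\top A(X_1)\cdots A(X_{2\nu})\,x'.$$
Its contractions are computed by matrix products in time $p^{O(M)}$, without storing it.

**Direction search.** Start from $\hat u=0$. Draw an integer in $\{0,\dots,4\rho^{-2}\}$ and repeat the following that many times. All finite choices are uniform.

1. Draw $y_0\in Y$. Filter the slab $\{y\in Y:|\langle\hat u,y-y_0\rangle|\le4\lambda^2\}$ and draw one of its cells $T$.
2. Draw $j\in\{2,\dots,M/2-1\}$. Let $\Theta=(W-4\lambda^6C_T)_+$ if $j=2$, and let $\Theta$ be the $j$-th chain of $T$ otherwise.
3. Draw a random contraction $v$ of $\Theta$ and a sign, and add $\pm\rho v/(2|v|)$ to $\hat u$.

**Proposition 6** (Proof in Appendix A.7). *Let $(Y,J)$ be a block, and let $u$ be a unit vector with $\|u\|_S\le M^{-2}$. The search returns $\hat u$ with $\|u-\hat u\|_W\le\lambda^{-17}$ with probability at least $p^{-\lambda^{O(1)}}$.*

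The Fisher step draws $N\in\{0,\dots,\lambda^{33}\}$, runs $N$ independent searches, and returns
$$H'=3\Big(I+W^{-1}+\frac\lambda4\sum_{i=1}^N\hat u_i\hat u_i^\top\Big)^{-1}.$$

**Proposition 7** (Proof in Appendix A.8). *In a block, $S\preceq H'\preceq I/20+3M^4S$ with probability at least $p^{-\lambda^{O(1)}}$.*

### 3.5 Stopping criterion and properties

Link two cell means of $Y$ when their distance is at most $R$, and call the connected components *clusters*. Let $\mathcal E$ be the set of unit vectors $(c-c')/|c-c'|$, for cell means $c,c'$ in different clusters. Put $\|x\|_{\mathcal E}=\max_{e\in\mathcal E}|\langle e,x\rangle|$, with value zero if $\mathcal E$ is empty.

The *core* of a cluster is the set of $y\in\mathbb R^p$ with $\|y-c\|_{\mathcal E}\le R/4$ for one of its means $c$. Cores are disjoint, because $\|c-c'\|_{\mathcal E}>R$ across clusters.

**Proposition 8** (Proof in Appendix A.9). *In a block, every cluster contains the mean of the home of some $k\in J$. For each $k\in J$, the core of the corresponding cluster has $P_k$-mass at least $1-\alpha$ and contains all but a fraction $\alpha/(2\lambda)$ of $G_k$.*

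**Algorithm 1: one run of the Fisher-filter algorithm.** Let $Y$ be the whole sample and $\hat C$ its covariance. Repeat the following phase at most $\lambda$ times.

1. Set $H\leftarrow(\lambda/w)\hat C$.
2. Apply the pooling step $H\leftarrow W$ to $Y$, $\lceil B+\lambda+\log p\rceil$ times.
3. Apply the Fisher step $H\leftarrow H'$ to $Y$, $\lambda$ times.
4. Compute the clusters of $Y$. If there are several, intersect $Y$ with a random core and begin a new phase. Otherwise stop, and return $H$ with the cores of the *whole* sample computed from $H$.

A run that does not stop, or that meets an undefined operation, is discarded.

### 3.6 Model selection

Perform $p^{\lambda^{O(1)}}$ independent runs and draw a second sample of size $n$. Accept a run if its cores miss at most a fraction $e^{-\lambda}/2$ of this sample, and each core contains at least a fraction $w/2$. Return an accepted run with the largest number of cores. The classifier labels each point by its core, and is arbitrary outside the cores.

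The following proposition justifies this rule. It does not require $H$ to be valid.

**Proposition 9** (Proof in Appendix A.9). *Suppose that the cores of a run have total $P$-mass at least $1-e^{-\lambda}$, and that each has mass at least $w/4$. Then there are at most $K$ cores. If there are exactly $K$, they can be numbered so that the $k$-th has $P_k$-mass at least $1-\varepsilon$.*

## 4 Conclusion and perspectives

We have shown that, for groups with comparable covariances and weights that are not too small, labels can be dispensed with in Fisher's discriminant analysis at a quasi-polynomial cost. The groups need only satisfy a Poincaré inequality, and their number is found along the way.

Two questions remain. First, we made no attempt to optimize the exponents. In particular, we do not reach the separation $\sqrt{\log(1/w)}$ and the time $p^{O(\log(1/w))}$ of the Gaussian conjecture of Buhai and Steurer, and we do not know whether a separation of order $\log(1/(w\varepsilon))$ suffices for all log-concave groups. Second, our result concerns a new algorithm and gives no convergence guarantee for Fisher-EM. It would be interesting to know whether a low-order direction search makes a useful initialization for it.

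## Appendix A: Proofs

### A.1 Regular samples

Let $\mathcal F$ be the class of Boolean combinations of at most three sets $\{f>0\}$, with $f$ a polynomial of degree at most $2M$. This class is affine invariant and has VC dimension $O((p+1)^{2M})$. The sample is *regular* if:

- $|G_k|\ge wn/2$ for all $k$, and at most $\alpha n/2$ points lie in no $G_k$;
- $P_k(E)-\alpha-\delta\le|G_k\cap E|/|G_k|\le2P_k(E)+\delta$ for all $k$ and all $E\in\mathcal F$;
- $\hat C\preceq1000p\operatorname{Cov}(P)$.

By Markov's inequality, $P_k(\|y-m_k\|_{S^{-1}}>r)\le p/r^2=\alpha/4$. The first condition then follows from Hoeffding's inequality. The second follows from the VC inequality, applied to $P_k$ conditioned on this ball. The third follows from Markov's inequality for $\operatorname{Tr}(\operatorname{Cov}(P)^{-1}\hat C)$. Together they hold with probability at least $0.99$.

Under (A2), every $F$ with $\|\nabla F\|_S\le1$ satisfies $P_k(F-\mathbb E_{P_k}F\ge t)\le3e^{-t/\sqrt\psi}$ (Bobkov and Ledoux, 1997, Section 4). Call such an $F$ *admissible* if the sets $\{F\ge t\}$ and $\{F\le t\}$ belong to $\mathcal F$. Simultaneously for all admissible $F$, all $t>0$ and both signs,
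$$\frac{|\{y\in G_k:\pm(F(y)-\mathbb E_{P_k}F)\ge t\}|}{|G_k|}\le6e^{-t/\lambda}+\delta.\tag{2}$$
This uniformity allows all later choices to depend on the sample.

**Lemma 1.** *Let $G'\subset G_k$.*

*(a) If $|G'|\ge(w/8)|G_k|$, then $\mathbb E_{G'}(y-m_k)(y-m_k)^\top\preceq2\lambda^4S$.*

*(b) If $|G'|\ge(1-2\lambda^{-2})|G_k|$, then $C_{G'}\succeq2S/\lambda$.*

*Proof.* (a) For $\|v\|_S=1$, inequality (2) gives
$$\mathbb E_{G'}\langle v,y-m_k\rangle^2\le\lambda^4+\frac8w\int_{\lambda^2}^r2t\,(12e^{-t/\lambda}+2\delta)\,dt\le2\lambda^4.$$

(b) Fix $v\neq0$ and $c\in\mathbb R$, and put $\xi=\langle v,y\rangle-c$ and $\sigma=\|v\|_{S_k}$. The function $\operatorname{sign}(\xi)(|\xi|-\sigma/4)_+$ is within $\sigma/4$ of $\xi$, so its standard deviation under $P_k$ is at least $3\sigma/4$. By (A2), $P_k(|\xi|>\sigma/4)\ge9/(16\psi)$. By regularity, this event contains a fraction at least $1/(2\psi)$ of $G'$. Hence $\mathbb E_{G'}\xi^2\ge\sigma^2/(32\psi)\ge2\|v\|_S^2/\lambda$ for every $c$. ∎

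### A.2 Filtering

*Proof of Proposition 1.* Put $\omega=w/10$. Given a set $T$ with $|T|\ge wn/4$ and a function $F$, let $a$ and $b$ be the $\lceil\omega|T|\rceil$-th smallest and largest values of $F$ on $T$. Let $Z(y)$ be the distance from $F(y)$ to $[a,b]$. We define two moves.

**Split.** Suppose that $b-a>10\lambda^4$, and let $t_0$ be a median of $F$ on $T$. Changing the sign of $F$ if necessary, we have $b\ge t_0+5\lambda^4$. For $1\le i\le2\lambda^2+1$, let $t_i=t_0+2\lambda^2i$, and let $x_i\in[\omega,1/2]$ be the fraction of $T$ on which $F\ge t_i$. Since $2\omega\ge e^{-\lambda}$, some $i$ satisfies $x_{i+1}\ge(1-\frac1{2\lambda})x_i$. Replace $T$ by the two sets
$$T_1=T\cap\{F\ge t_i\},\qquad T_2=T\cap\{F<t_{i+1}\}.$$
With $c=1+1/\lambda$, we have $x_i^c\le2^{-1/\lambda}x_i\le x_{i+1}$. Therefore
$$|T_1|^c+|T_2|^c\le|T|^c.\tag{3}$$

**Trim.** Suppose that $b-a\le10\lambda^4$. If some points have $Z>2r$, remove them. Otherwise, if some $t\ge4\lambda^2$ satisfies
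$$x:=|T\cap\{Z\ge t\}|/n\ge e^{-t/(2\lambda)}+\sqrt\delta,$$
remove the points with $Z\ge t$.

Call $F$ *stable* on $T$ if no move applies.

**The procedure.** Start from $Y$, and discard every set with fewer than $wn/4$ points. For a current set $T$, first test the admissible functions $|y-y_0|$, for $y_0\in T$, and make a move if one is unstable. If all are stable, then $\operatorname{diam}T\le4r+10\lambda^4\le5r$.

Next test (1), which amounts to checking that a quadratic form in the coefficients of $f$ is nonnegative. If it holds, declare $T$ a cell. Otherwise take a violating $f$, shifted to have median zero, and define
$$D^2=\sum_{i=1}^ML^{2i}\|\nabla^if\|_F^2,\qquad Q_\pm=(f_\pm^2+D^2)^{1/2},\qquad F_\pm=L\log Q_\pm.$$
Since $f$ is not constant, $D>0$ everywhere. Now $Q_\pm$ is the norm of the vector $(f_\pm,L\nabla f,\dots,L^M\nabla^Mf)$, whose derivative in any unit direction has norm at most $D/L$. Thus $F_\pm$ is $1$-Lipschitz. Its level sets belong to $\mathcal F$, so it is admissible. We claim that $F_+$ or $F_-$ is unstable, and we make the corresponding move.

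To prove the claim, suppose that $F_+$ is stable and put $\bar D^2=\mathbb E_TD^2$. At least a quarter of $T$ has $f\le0$ and $D\le2\bar D$. Hence $a\le L\log(2\bar D)$, and
$$Q_+^2\le4\bar D^2e^{20/\lambda}e^{2Z/L}.$$
For $y,y'\in T$, Taylor's formula bounds each of the $M+1$ entries of the above vector at $y$ by $(1+e(5r)^M)Q_+(y')$. So $Q_+(y)\le r^{2M}Q_+(y')$, which gives $e^{2Z/L}\le r^{4M}$ on $T$. By stability, for $t\ge4\lambda^2$, the fraction of $T$ with $Z\ge t$ is at most $(4/w)(e^{-t/(2\lambda)}+\sqrt\delta)$. Integrating,
$$\mathbb E_Te^{2Z/L}\le e^{8/\lambda^3}+\frac4w\big(e^{-\lambda}+r^{4M}\sqrt\delta\big)\le1.1.$$
Thus $\mathbb E_Tf_+^2\le5\bar D^2$. If $F_-$ were also stable, we would get $\operatorname{Var}_Tf\le10\bar D^2$, a contradiction.

**Items 1 and 2.** By (3), the sets present at any time satisfy $\sum|T|\le(4/w)^{1/\lambda}|Y|\le2|Y|$, so there are at most $8/w$ of them. Every move produces strictly smaller sets, so there are $O(n/w)$ moves. This proves items 1 and 2 and the time bound, whether or not $H$ is valid.

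**Item 3.** We follow a branch whose sets contain at least $90\%$ of $G_k$, and hence at least $0.45wn$ of its points. Let $c_k=\mathbb E_{P_k}F$ for the function used in a move.

At a split, follow $T_1$ if $c_k\ge t_i+\lambda^2$, and $T_2$ otherwise. By (2), at most a fraction $7e^{-\lambda}$ of $G_k$ is lost. Each split multiplies the size by at most $1-\omega$, so the branch has at most $\lambda/\omega$ splits.

At a trim, some point of $G_k$ has its value in $[a,b]$, because fewer than $2\omega|T|$ points do not. Since $\operatorname{diam}G_k\le2r$, no point of $G_k$ has $Z>2r$. Also, $c_k$ is within $\lambda^2$ of $[a,b]$, since otherwise (2) would place more than $\omega|T|$ points on one side of this interval. Removing $\{Z\ge t\}$ therefore loses a fraction of $G_k$ at most
$$12e^{-(t-\lambda^2)/\lambda}+2\delta\le12e^{-\lambda}x.$$
The values of $x$ along the branch sum to at most one.

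The total loss is at most $(7\lambda/\omega+12)e^{-\lambda}\le\lambda^{-2}$. This maintains the $90\%$ condition by induction and proves item 3. ∎

### A.3 Moments and cumulants of a cell

*Proof of Proposition 2.* Let $f$ have degree at most two, with $\mathbb E_Tf=0$, and let $s\le M/2$ be a power of two. Put
$$b=\|f\|_{2s},\qquad\Gamma_s=2sL\,\big\||\nabla f|\big\|_{2s}+2s^2L^2\|\nabla^2f\|_F.$$
Frobenius norms of Taylor coefficients are submultiplicative. Thus $\|\nabla^i(f^s)\|_F/i!$ is at most the coefficient of $t^i$ in $(|f|+t|\nabla f|+t^2\|\nabla^2f\|_F/2)^s$. Hölder's inequality, the bound $i!\le(2s)^i$ for $i\le 2s$, and (1) give
$$(\operatorname{Var}_Tf^s)^{1/2}\le4\big[(b+\Gamma_s)^s-b^s\big].$$
If $b\ge10s\Gamma_s$, the right side is at most $b^s/2$, and then $b^{2s}\le\frac43(\mathbb E_Tf^s)^2$. It follows that $\|f\|_2\le10\Gamma_1$ and, for $s\ge2$,
$$\|f\|_{2s}\le\max\big\{10s\Gamma_s,\ (4/3)^{1/(2s)}\|f\|_s\big\}.$$
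By induction, $\|f\|_{2s}\le20s\Gamma_s$. For linear $f$, this is item 1.

Now take $f=(y-\bar y_T)^\top A(y-\bar y_T)-\operatorname{Tr}(AC_T)$, with $A$ symmetric and $\|A\|_F=1$. Item 1, applied to the rows of $A$, and Minkowski's inequality give $\||\nabla f|\|_{2s}\le80s^2L$. Hence $\|f\|_{2s}\le3280s^4L^2$.

Choose $s\in[\lambda,2\lambda]$. For $T'$ as in item 2, Hölder's inequality gives $|\mathbb E_{T'}f|\le2\|f\|_{2s}$. The linear and quadratic cases yield
$$|\bar y_{T'}-\bar y_T|\le320\lambda^7,\qquad\|C_{T'}-C_T\|_F=O(\lambda^{14}),$$
which proves item 2. Item 4 follows by taking $T'=T\cap G_k$ and using Lemma 1.

For item 3, define the symmetric Appell tensors $\mathcal A_j$ by
$$\frac{e^{\langle\theta,y\rangle}}{\mathbb E_Te^{\langle\theta,y\rangle}}=\sum_{j\ge0}\frac{\langle\mathcal A_j(y),\theta^{\otimes j}\rangle}{j!}.$$
For a symmetric tensor $\Phi$ of order $j$, put $f_\Phi=\langle\mathcal A_j,\Phi\rangle/j!$. For $j\ge1$, we have $\mathbb E_Tf_\Phi=0$ and $\partial_lf_\Phi=f_{\Phi(e_l,\cdot)}$, where $e_l$ is the $l$-th basis vector. Let $N_j=\sup_{\|\Phi\|_F=1}\|f_\Phi\|_2$, so that $N_0=1$. By (1),
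$$N_j^2\le16\sum_{i=1}^jL^{2i}N_{j-i}^2,$$
and induction gives $N_j\le(5L)^j$ for $j\le M$. Differentiating the cumulant generating function shows that, for $j\ge1$,
$$\langle\kappa_{j+1}(v,\cdot),\Phi\rangle=j!\,\mathbb E_T[\langle v,y-\bar y_T\rangle f_\Phi].$$
By (1) and the Cauchy–Schwarz inequality, this is at most $4L\,j!\,(5L)^j\|\Phi\|_F$, which proves item 3. ∎

### A.4 Pooling

*Proof of Proposition 3.* Let $G_k'$ be the part of $G_k$ in its home. For $k\in J$, these sets are disjoint and together contain at least half of $Y$. The scatter matrix of a set dominates the sum of those of disjoint subsets. Lemma 1(b) thus gives
$$W\succeq\frac\lambda{|Y|}\sum_{k\in J}|G'_k|\,C_{G_k'}\succeq S.$$

Any cell $T$ has at least $wn/8$ points that are not strays. So for some $k\in J$, the set $T'=T\cap G_k$ contains a fraction $w/8$ of $G_k$. Lemma 1(a) and item 2 of Proposition 2 give $|\bar y_T-m_k|\le\lambda^8$ and $\|C_T-2\lambda^4S\|_+\le\lambda^{15}$. Since $\sum|T|\le2|Y|$, summing gives the bound on $\|W-4\lambda^5S\|_+$.

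Finally, write $v^\top C_Tv=\frac12\mathbb E\langle v,y-y'\rangle^2$, with $y,y'$ independent and uniform on $T$. Pairs containing a stray have probability at most $8\alpha/w$. By the Cauchy–Schwarz inequality and item 1 of Proposition 2, they contribute at most $|v|^2/(40\lambda)$. By Lemma 1(a), the other pairs contribute at most
$$\frac{24\lambda^4}{w}\|v\|_S^2+\frac32\max_{k,l\in J}\langle v,m_k-m_l\rangle^2.$$
Summing over the cells gives $W\preceq e^\lambda A_J+I/20$. ∎

### A.5 An edge forces a large cumulant

*Proof of Proposition 4.* We may assume that $s=1$. Suppose that all cumulants of orders $3\le j\le q$ are at most $q^{-j}$ in absolute value, and let $z$ be standard normal. For $j\le q$, the quantity $|\mathbb E\xi^j-\mathbb Ez^j|/j!$ is at most the coefficient of $t^j$ in
$$e^{t^2/2}\Big[\exp\Big(\sum_{i\ge3}\frac{(t/q)^i}{i!}\Big)-1\Big].$$
This series has nonnegative coefficients, and at $t=\sqrt j$ the bracket is at most $q^{-3/2}/4$. Using $j!\le e\sqrt j\,(j/e)^j$, we obtain
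$$|\mathbb E\xi^j-\mathbb Ez^j|\le(j/e)^{j/2}/q.$$
For even $j$, we have $\mathbb Ez^j\ge(j/e)^{j/2}$. Hence $\mathbb E\xi^{q-1}\ge\frac12((q-1)/e)^{(q-1)/2}$, and Jensen's inequality gives $\mathbb E|\xi|^q\ge\frac18(q/e)^{q/2}$. Since $q$ is odd, $|\mathbb E\xi^q|\le\frac1{33}(q/e)^{q/2}$. Therefore
$$\mathbb E\xi_+^q=\tfrac12\big(\mathbb E|\xi|^q+\mathbb E\xi^q\big)\ge\tfrac1{32}(q/e)^{q/2}.$$
This implies $\|\xi_+\|_q\ge\sqrt q/2$, a contradiction. ∎

### A.6 Random contractions

*Proof of Proposition 5.* Normalize $\|\Theta\|_F=1$ and put $t=2/\rho^2$. Let $z_1,z_2,\dots$ be independent with law $\mathcal N(\sqrt t\,h,I)$, whose second moment matrix is $I+thh^\top$. The numbers $b_i=\mathbb E\|\Theta(z_1,\dots,z_i,\cdot)\|_F^2$ satisfy $b_0=1$ and
$$b_i=b_{i-1}+t\,\mathbb E\|\Theta(z_1,\dots,z_{i-1},h,\cdot)\|_F^2.$$
Moreover, $b_\ell\ge t^\ell\langle\Theta,h^{\otimes\ell}\rangle^2\ge2^\ell$. So $b_i\ge2b_{i-1}$ for some $i$.

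Leave slot $i$ free. Fill the earlier slots with $z_1,\dots,z_{i-1}$ and the later ones with standard Gaussian vectors. Under this law, denoted $\mathbb Q$, the contraction satisfies
$$\mathbb E|v|^2=b_{i-1}>0,\qquad\mathbb E\langle v,h\rangle^2\ge\rho^2\,\mathbb E|v|^2/2.$$
Any Gaussian vector $x$, centered or not, satisfies $\mathbb E|x|^4\le3(\mathbb E|x|^2)^2$. Applying this slot by slot, with Minkowski's inequality, gives $\mathbb E|v|^4\le3^\ell(\mathbb E|v|^2)^2$.

The variable $X=\langle v,h\rangle^2-\rho^2|v|^2/4$ has $\mathbb EX\ge\rho^2\mathbb E|v|^2/4$ and $X\le|v|^2$. By the Cauchy–Schwarz inequality, $\mathbb Q(X>0)\ge\rho^4/(16\cdot3^\ell)$. The density of $\mathbb Q$ with respect to the standard Gaussian law has second moment at most $e^{t\ell}$. Under the standard law, $X>0$ therefore has probability at least $\mathbb Q(X>0)^2e^{-t\ell}$. Finally, slot $i$ is chosen with probability $1/\ell$. ∎

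### A.7 Direction search

*Proof of Proposition 6.* Put $h=u-\hat u$, $\eta=\lambda^{-17}$ and $q=M/2-1$. Suppose that $|h|\le1$ and $\|h\|_W>\eta$. We show that one iteration decreases $|h|^2$ by $\rho^2/4$ with probability at least $p^{-\lambda^{O(1)}}$. This suffices: initially $|h|=1$, so at most $4\rho^{-2}$ consecutive successes lead to $\|h\|_W\le\eta$, and the right number of iterations is drawn with probability $1/(4\rho^{-2}+1)$.

**Choice of the cell.** Let $k_*\in J$ maximize $\langle u,m_k\rangle$, and write $m_*=m_{k_*}$. Since $|\hat u|\le2$, inequality (2) shows that all but a fraction $13e^{-\lambda}$ of $G_{k_*}$ satisfies $|\langle\hat u,y-m_*\rangle|\le2\lambda^2$. With probability at least $w/4$, $y_0$ is such a point. The slab then contains a fraction $1-\lambda^{-2}$ of $G_{k_*}$, and $|\langle\hat u,y-m_*\rangle|\le6\lambda^2$ on the slab. With probability at least $w/8$, the chosen cell $T$ is the home of $k_*$.

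**The edge.** Let $\xi=\langle h,y-\bar y_T\rangle$ on $T$, and let $s$ be its standard deviation. Call a point exceptional if it is a stray, or if it lies in some $G_k$ with $k\in J$ and has $\langle u,y-m_k\rangle>\lambda^2$. By (2), applied to $M^2u$, there are at most $2\alpha n$ exceptional points. They form a fraction at most $e^{-M^2}$ of $T$. For any other point $y\in T\cap G_k$, the choice of $k_*$ gives
$$\xi\le\langle h,m_*-\bar y_T\rangle+\langle u,y-m_k\rangle-\langle\hat u,y-m_*\rangle\le\lambda^8+7\lambda^2.$$
By Proposition 2, $\|\xi\|_M\le10M^2L$. The exceptional points thus contribute at most $e^{-M^2/2}(10M^2L)^q\le1$ to $\mathbb E_T\xi_+^q$. Hence
$$\|\xi_+\|_q\le2\lambda^8.\tag{4}$$

We now show that one of the available tensors satisfies the hypothesis of Proposition 5.

**Case 1: $s\le4\lambda^8/\sqrt q$.** Take $\Theta=(W-4\lambda^6C_T)_+$. Since $q\ge128\lambda^{56}$,
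$$h^\top\Theta h\ge\eta^2-64\lambda^{22}/q\ge\eta^2/2.$$
By Proposition 3 and item 4 of Proposition 2,
$$\|\Theta\|_F\le\|W-4\lambda^5S\|_++4\lambda^5\|S-\lambda C_T\|_+\le\lambda^{22}.$$
Hence $h^\top\Theta h\ge\rho^2\|\Theta\|_F$.

**Case 2: $s>4\lambda^8/\sqrt q$.** By (4) and Proposition 4, $|\kappa_j(h,\dots,h)|\ge M^{-2j}$ for some $3\le j\le q$. The chain $\Theta_j$ has order $\ell=2+2\nu(j-2)$. With $A=A(h,\dots,h)$, Jensen's inequality and $|h|\le1$ give
$$\langle\Theta_j,h^{\otimes\ell}\rangle=h^\top A^{2\nu}h\ge(h^\top Ah)^{2\nu}\ge M^{-4j\nu}.$$
Let $X$ range over the tuples of $j-2$ basis vectors. Item 3 of Proposition 2 says that $\sum_XA(X)^2\preceq(5LM)^{2j}I$. Summing over one tuple at a time,
$$\|\Theta_j\|_F^2=\sum_{X_1,\dots,X_{2\nu}}\|A(X_1)\cdots A(X_{2\nu})\|_F^2\le p\,(5LM)^{4j\nu}\le M^{8j\nu}.$$
Since $8j\nu\le12\ell$, we obtain $\langle\Theta_j,h^{\otimes\ell}\rangle\ge\rho^\ell\|\Theta_j\|_F$.

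**Progress.** The right $j$ is drawn with probability at least $1/M$, and $\ell=O(M\log p)$. By Proposition 5, $|\langle v,h\rangle|>\rho|v|/2$ with probability at least $p^{-\lambda^{O(1)}}$. With the right sign, the update decreases $|h|^2$ by at least $\rho^2/2-\rho^2/4=\rho^2/4$. ∎

### A.8 The Fisher step

*Proof of Proposition 7.* Let $V$ be spanned by the eigenvectors of $S$ with eigenvalues at most $M^{-4}$. Let $u_1,\dots,u_N$ be orthonormal eigenvectors of the compression of $W$ to $V$, corresponding to all its eigenvalues above $10^{-3}$. Since $4\lambda^5M^{-4}\le1/2000$, Proposition 3 gives $N\le(4000\lambda^{16})^2\le\lambda^{33}$.

By Proposition 6, with probability at least $p^{-\lambda^{O(1)}}$, the algorithm draws this $N$ and finds $\hat u_i$ with $\|u_i-\hat u_i\|_W\le\eta=\lambda^{-17}$ for every $i$. As $S\preceq W$, we then have $\|\hat u_i\|_S\le2\eta$.

Inverse matrices add under infimal convolution of quadratic forms, so
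$$\|x\|_{H'}^2=3\min\Big\{|x_1|^2+\|x_2\|_W^2+\tfrac4\lambda|a|^2:\ x=x_1+x_2+\sum_ia_i\hat u_i\Big\}.$$
For any such decomposition, $\eta\sqrt N\le\lambda^{-1/2}$ implies
$$\|x\|_S\le|x_1|+\|x_2\|_W+2\lambda^{-1/2}|a|.$$
The Cauchy–Schwarz inequality gives $S\preceq H'$.

For the upper bound, let $x_V$ be the projection of $x$ on $V$. Choose $x_1=x-x_V$ and $a_i=\langle x,u_i\rangle$. Then $|x_1|^2\le M^4\|x\|_S^2$, and
$$x_2=\Big(x_V-\sum_ia_iu_i\Big)+\sum_ia_i(u_i-\hat u_i)$$
satisfies $\|x_2\|_W\le(10^{-3/2}+\lambda^{-1/2})|x|$. Hence $\|x\|_{H'}^2\le3M^4\|x\|_S^2+|x|^2/20$. ∎

### A.9 Cores and model selection

*Proof of Proposition 8.* By Propositions 2 and 3, every cell mean is within $2\lambda^8<R$ of the mean of a home. This proves the first claim. A point outside the core associated with $k$ has $|\langle e,y-m_k\rangle|>R/8$ for some $e\in\mathcal E$. Since $|\mathcal E|\le64/w^2$, the fraction of $G_k$ formed by such points is at most
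$$\frac{64}{w^2}\big(12e^{-R/(8\lambda)}+2\delta\big)\le\frac\alpha{2\lambda}.$$
The same bound holds for their $P_k$-mass. ∎

*Proof of Proposition 9.* The case of one core is immediate. Otherwise, work in the coordinates of the run, in which (A2) still holds. Fix $k$, and note that the $P_k$-mass outside the cores is at most $\tau=e^{-\lambda}/w$.

Let $e\in\mathcal E$ and $\sigma=\|e\|_{S_k}$. On the cores, $\xi=\langle e,y\rangle$ lies in a union of intervals of total length at most $4R/w$. Let $\phi$ have derivative zero on this union and one elsewhere. Then $\xi-\phi(\xi)$ has standard deviation at most $2R/w$, while (A2) gives $\operatorname{Var}_{P_k}\phi(\xi)\le\psi\sigma^2\tau$. Thus $\sigma\le2R/w+\sigma\sqrt{\psi\tau}$, and so $\sigma\le4R/w$.

Let $\Omega$ be the core of largest $P_k$-mass, so that $P_k(\Omega)\ge w/16$. Define
$$F(y)=\min\Big\{1,\big(\min_c\|y-c\|_{\mathcal E}-R/4\big)_+\Big\},$$
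where $c$ ranges over the means of its cluster. This function is $0$ on $\Omega$ and $1$ on the union $\Omega'$ of the other cores. Almost everywhere, its gradient lies in $\mathcal E\cup\{0\}$ and vanishes on the cores. Hence
$$P_k(\Omega)P_k(\Omega')\le\operatorname{Var}_{P_k}F\le\psi(4R/w)^2\tau.$$
It follows that $P_k(\Omega)\ge1-w\varepsilon/10$.

Each group is thus assigned to one core. A core to which no group is assigned has $P$-mass at most $w\varepsilon/10<w/4$, which is excluded. The assignment is therefore onto, and it is a bijection if there are $K$ cores. ∎

### A.10 Proofs of the theorems

*Proof of Theorem 2.* Fix a regular sample. Call a run *good* if every Fisher step satisfies the conclusion of Proposition 7, and every random core belongs to a cluster with the fewest indices $k\in J$.

Initially, $J=\{1,\dots,K\}$ and the defect is at most $\alpha/2$. By Proposition 8, each restriction in a good run leaves a nonempty $J$ of at most half the size, and increases the defect by at most $\alpha/(2\lambda)$. There are thus at most $1+\log_2K\le\lambda$ phases, all performed on blocks. A run is good with probability at least $p^{-\lambda^{O(1)}}$.

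Consider a phase of a good run, in the original coordinates. By Lemma 1(b) and regularity, its initial matrix satisfies
$$S\preceq H\preceq(1000p\lambda/w)\,e^BS.$$
Each pooling step preserves validity and gives a matrix at most $e^\lambda A_J+H/20$. After step 2, we therefore have $H\preceq3e^\lambda A_J$. Each Fisher step preserves validity and gives a matrix at most $H/20+3M^4S$. After step 3,
$$S\preceq H\preceq e^{-\lambda}A_J+4M^4S.\tag{5}$$

In the last phase, there is a single cluster. Hence $\|m_k-m_l\|_{H^{-1}}\le9R/w$ for all $k,l\in J$. Since $K\le1/w$, this gives $A_J\preceq S+81R^2w^{-4}H$. Substituting in (5) and using $81R^2w^{-4}e^{-\lambda}\le1/2$, we conclude that
$$S\preceq H\preceq10M^4S\preceq\lambda^{229}S.\tag{6}$$

Every run takes time $B\,p^{\lambda^{O(1)}}$. Among $p^{\lambda^{O(1)}}$ independent runs, one is good with probability at least $0.99$. ∎

*Proof of Theorem 1.* Since $\Delta\ge\lambda^{343}\ge M^6$, the matrix in (6) satisfies
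$$\|m_k-m_l\|_{H^{-1}}\ge M^4/4>R+2\lambda^8\qquad(k\ne l).$$
The whole sample is a block, so each of its cell means is within $\lambda^8$ of some $m_k$, and each $m_k$ has such a cell mean. A good run therefore returns exactly $K$ cores. By Proposition 8, the $k$-th has $P_k$-mass at least $1-\alpha$.

By Hoeffding's inequality and a union bound, with probability at least $0.99$, the second sample estimates the masses of all cores of all runs, and of their unions within each run, to within $e^{-\lambda}/4$. On this event, a good run is accepted, and every accepted run satisfies the hypotheses of Proposition 9. The selected run thus has exactly $K$ cores, and its classifier has error at most $\varepsilon$ on every group. The total failure probability is at most $0.03$. ∎

## References

- Anderson, P., Bafna, M., Buhai, R.-D., Kothari, P. K. and Steurer, D. (2024). Dimension reduction via sum-of-squares and improved clustering algorithms for non-spherical mixtures. arXiv:2411.12438.
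- Bakshi, A. and Kothari, P. K. (2020). Outlier-robust clustering of non-spherical mixtures. arXiv:2005.02970.
- Bakshi, A., Kothari, P. K., Rajendran, G., Tulsiani, M. and Vijayaraghavan, A. (2024). Efficient certificates of anti-concentration beyond Gaussians. arXiv:2405.15084.
- Bizeul, P., Klartag, B. and Lehec, J. (2026). Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.
- Bobkov, S. and Ledoux, M. (1997). Poincaré's inequalities and Talagrand's concentration phenomenon for the exponential distribution. *Probability Theory and Related Fields* 107.
- Bouveyron, C. and Brunet, C. (2012). Simultaneous model-based clustering and visualization in the Fisher discriminative subspace. *Statistics and Computing* 22.
- Brubaker, S. C. and Vempala, S. (2008). Isotropic PCA and affine-invariant clustering. *FOCS*.
- Bruna, J., Regev, O., Song, M. J. and Tang, Y. (2021). Continuous LWE. *STOC*.
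- Buhai, R.-D. and Steurer, D. (2023). Beyond parallel pancakes: quasi-polynomial time guarantees for non-spherical Gaussian mixtures. *COLT*.
- Diakonikolas, I., Kane, D. M., Karmalkar, S., Lee, J. C. H. and Pittas, T. (2025). On learning parallel pancakes with mostly uniform weights. *ICML*.
- Diakonikolas, I., Kane, D. M. and Kongsgaard, D. (2020). List-decodable mean estimation via iterative multi-filtering. arXiv:2006.10715.
- Diakonikolas, I., Kane, D. M. and Stewart, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. *FOCS*.
- Diakonikolas, I., Kane, D. M. and Stewart, A. (2018). List-decodable robust mean estimation and learning mixtures of spherical Gaussians. *STOC*.
- Hopkins, S. B. and Li, J. (2018). Mixture models, robustness, and sum of squares proofs. *STOC*.
- Jouvin, N., Bouveyron, C. and Latouche, P. (2021). A Bayesian Fisher-EM algorithm for discriminative Gaussian subspace clustering. *Statistics and Computing* 31; arXiv:2012.04620.
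- Kannan, R., Salmasian, H. and Vempala, S. (2008). The spectral method for general mixture models. *SIAM Journal on Computing* 38.
- Kothari, P. K. and Steinhardt, J. (2017). Better agnostic clustering via relaxed tensor norms. arXiv:1711.07465.
- Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.
- Schramm, T. and Steurer, D. (2017). Fast and robust tensor decomposition with applications to dictionary learning. *COLT*.
- Storozhenko, A. (2026). On the SoS certifiability of log-concave distributions. arXiv:2609.30105.
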